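# Equidistribution of characteristic polynomials on irrational cosets of $SL_n(\mathbb Z)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the characteristic polynomial of $A\gamma$, where $A$ is a fixed real matrix and $\gamma$ runs over $SL_n(\mathbb Z)$. For every $n\ge2$ and every irrational Diophantine $A$, in particular every irrational algebraic $A$, we prove an asymptotic formula for the number of irreducible $A\gamma$ of bounded height whose characteristic polynomial lies in a given region. The Diophantine condition cannot be dropped. The proof combines equidistribution of unipotent flows with a new estimate for the probability that two lattices enter the cusp together.

## 1. Introduction.

Let $F$ be a polynomial map with irrational coefficients on a variety with many integer points. Given a bounded region $B$, one can count the integer points of height less than $T$ which $F$ sends into $B$. One expects this count to be asymptotic to the volume of the corresponding set of real points. For individual maps in few variables, this has been confirmed only in special cases.

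For indefinite quadratic forms, density of the values is Margulis' theorem [Mar]. The asymptotic formula is due to Dani and Margulis [DM] and to Eskin, Margulis and Mozes [EMM1]. The signatures $(2,2)$ and $(2,1)$ are critical: the formula can fail, and it was proved under Diophantine conditions in [EMM2] and by W. Kim [Kim]. Recently Kim and Oh [KO] settled a critical problem of higher degree, the determinant on lattices in $M_n(\mathbb R)$. On the variety $SL_n$, Gorodnik and Weiss [GW] treated the Gram matrix map.

Here we consider the characteristic polynomial. Let $G=SL_n(\mathbb R)$ and $\Gamma=SL_n(\mathbb Z)$. Let $\chi(X)\in\mathbb R^{n-1}$ list the coefficients of $t,\dots,t^{n-1}$ in $\det(tI-X)$. Eskin, Mozes and Shah [EMS] counted integer matrices with a given irreducible characteristic polynomial. Ghosh, Gorodnik and Nevo [GGN] studied the twisted maps
$$\gamma\mapsto\chi(g_1^{-1}\gamma g_2)=\chi(A\gamma),\qquad A=g_2g_1^{-1},$$
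and obtained a rate of density for $n=3$ and almost every twist. To my knowledge, no asymptotic formula was known for any individual irrational $A$ when $n\ge3$.

Call $A\in G$ *irrational* if it is not a multiple of a rational matrix. For a rational subspace $W$ let $d(W)$ be the covolume of $W\cap\mathbb Z^n$. Put $\operatorname{dist}(V,W)=\|\pi_V-\pi_W\|$, where $\pi$ denotes orthogonal projection and $\|\cdot\|$ is the operator norm. Call $A$ *Diophantine* if there are $c,\mu>0$ such that, for all rational subspaces $V,W$ of equal dimension,
$$AV=W\quad\text{or}\quad \operatorname{dist}(AV,W)\ge c\,(d(V)d(W))^{-\mu}.\tag{1.1}$$
Call $X\in G$ *irreducible* if it preserves no proper nonzero rational subspace.

A *height* is a continuous semialgebraic function $H:G\to(0,\infty)$ such that
$$H(X)\asymp\max_{0\le j<n}\|X^j\|$$
whenever $\chi(X)$ stays in a bounded set. Examples are $\|X\|$ for $n=2$ and $\max(\|X\|,\|X^{-1}\|)$ for $n=3$. Let $m$ be the Haar measure on $G$ for which $\Gamma$ has covolume one.

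**Theorem 1.1.** *Let $n\ge2$ and let $A\in G$ be irrational and Diophantine. Let $H$ be a height, and let $B\subset\mathbb R^{n-1}$ be a bounded semialgebraic set with nonempty interior. Put*
$$R_T=\{X\in G:\chi(X)\in B,\ H(X)<T\},$$
*and let $N_A^*(T)$ be the number of irreducible elements of $A\Gamma\cap R_T$. Then, as $T\to\infty$,*
$$N_A^*(T)\sim m(R_T)\sim C_{B,H}\,T^{\lfloor n^2/4\rfloor}(\log T)^{\epsilon_n}.$$
*Here $C_{B,H}>0$, and $\epsilon_n$ is $0$ for even $n$ and $1$ for odd $n$.*

*Remark 1.2.* Every $A$ with algebraic entries is Diophantine. Indeed, if $v,w$ are integral Plücker vectors of $V,W$, then Liouville's inequality applies to the $2\times2$ minors of the pair $(Av,w)$. Almost every $A$ is Diophantine by the Borel–Cantelli lemma.

*Remark 1.3.* If the entries of $A$ are linearly independent over $\mathbb Q$, then every element of $A\Gamma$ is irreducible. For example, $A$ could be proportional to $(\sqrt{p_{ij}})$ with distinct primes $p_{ij}$. In general the reducible elements must be removed. For $n=2$ and diagonal $A$, the triangular elements of $A\Gamma$ already supply $\asymp T$ matrices with a single characteristic polynomial.

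*Remark 1.4.* By Lemma 5.1, $H(X)$ is comparable to the least condition number of a matrix conjugating $X$ into a fixed large ball. For $n\ge3$ the norm $\|X\|$ alone is not a height in our sense, and no asymptotic formula is claimed for it.

*Remark 1.5.* The problem is critical for every $n$: Section 6 shows that the formula fails for some irrational $A$. For $n=2$ we are counting values of a linear form on a quadric. In that case a logarithmic upper bound and counterexamples of this kind are due to Sargent [Sar].

### Outline of the paper

Let $K=SO(n)$, with Haar probability measure $dk$. The dynamical input is the following case of [Sh, Theorem 1.1 and Corollary 1.2].

**Shah's Equidistribution Theorem.** *Suppose $G$ is embedded in a connected Lie group $L$, that $\Delta$ is a lattice in $L$, and that $Gx$ is dense in $L/\Delta$. Then for $\phi\in C(K)$ and $\Phi\in C_c(L/\Delta)$,*
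$$\int_K\phi(k)\Phi(gkx)\,dk\to\int_K\phi\int_{L/\Delta}\Phi\qquad\text{as }g\to\infty\text{ in }G,$$
*where $L/\Delta$ carries its invariant probability measure.*

We apply this to the pair of lattices $(\mathbb Z^n,A\mathbb Z^n)$, with a function that counts bounded linear maps from one lattice onto the other. This function is unbounded, so, as in [EMM1], the main work is to control the cusp. Estimates for one lattice at a time lose a factor $(\log T)^{n-1}$. We recover it by showing that the two lattices rarely degenerate together, unless they do so along a common subspace.

Section 2 fixes notation and states the dynamical results. Section 3 proves the cusp estimate and Section 4 the ergodic theorem. Section 5 deduces Theorem 1.1, and Section 6 gives the counterexamples.

## 2. Set up.

### 2.1. Main results.

Fix $B$ and $H$ as in Theorem 1.1, and put $N_A(T)=\#(A\Gamma\cap R_T)$. Without a Diophantine condition we prove the following.

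**Theorem 2.1.**

(I) *For every $A\in G$ and all large $T$, $N_A(T)\ll m(R_T)(\log T)^{n-1}$.*

(II) *For every irrational $A$, $\liminf_{T\to\infty}N_A^*(T)/m(R_T)\ge1$.*

The letters $c,C$ denote positive constants which may change from line to line. They and the implied constants may depend on the fixed data. Constants in exponents such as $e^{O(\ell)}$ depend only on $n$. We write $\Pr$ for Haar probability on $K$ or $K\times K$.

### 2.2. Lattices and flags.

Let $\mathcal X=G/\Gamma$ be the space of unimodular lattices. For $\Lambda\in\mathcal X$ and a $\Lambda$-rational subspace $W$, let $d_\Lambda(W)$ be the covolume of $\Lambda\cap W$. For a $\Lambda$-rational complete flag $F=(F_1\subset\dots\subset F_{n-1})$ define
$$v_\Lambda(F)=(\log d_\Lambda(F_j))_{j}\in\mathbb R^{n-1},\qquad w_\Lambda(F)=e^{-\rho(v_\Lambda(F))},\qquad \rho(v)=2\sum_jv_j .$$
We call $w_\Lambda(F)$ the *weight* of $F$, and write $|v|=\max_j|v_j|$.

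Let $\lambda_1\le\dots\le\lambda_n$ be the successive minima of $\Lambda$, and put
$$\delta(\Lambda)=\prod_{i<j}\lambda_j/\lambda_i\ge1 .$$
A flag spanned by independent lattice vectors of lengths $\lambda_1,\lambda_2,\dots$ is called *reduced*. We use three standard consequences of Minkowski's second theorem, in which $\ell\ge1$.

* **(M1)** A reduced flag has $d_\Lambda(F_j)\asymp\lambda_1\cdots\lambda_j\ll1$ and $w_\Lambda(F)\asymp\delta(\Lambda)$. Hence $1+|v_\Lambda(F)|\asymp1+\log\delta(\Lambda)$.
* **(M2)** If some flag has $|v_\Lambda(F)|\le\ell$, then $\delta(\Lambda)\le e^{O(\ell)}$.
* **(M3)** Suppose $\delta(\Lambda)\le e^\ell$. Then at most $e^{O(\ell)}$ rational subspaces $W$ have $d_\Lambda(W)\le e^\ell$. All successive minima of the following lattices lie between $e^{-O(\ell)}$ and $e^{O(\ell)}$: the exterior powers of $\Lambda$, the lattices $\Lambda\cap W$ and $\Lambda^*\cap W^\perp$ for such $W$, and the quotients formed from two nested such subspaces.

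Let $\mathcal D$ be the set of $a=\operatorname{diag}(a_1,\dots,a_n)\in G$ with $0<a_1\le\dots\le a_n$. Put
$$\alpha_j(a)=\log(a_{j+1}/a_j),\qquad\tau_j(a)=-\log(a_1\cdots a_j),\qquad|a|=\sum_j\alpha_j(a).$$
Then $|a|/n\le\tau_j(a)\le n|a|$ for $1\le j<n$. Let $E$ be the flag with $E_j=\langle e_1,\dots,e_j\rangle$.

### 2.3. Equidistribution of measures.

Let $G$ act diagonally on $\mathcal X^2$, and put $x_A=(\mathbb Z^n,A\mathbb Z^n)$. For $f\in C_c(G)$ define
$$\Theta_f(\Lambda,\Lambda')=\sum_{\omega\in G,\ \omega\Lambda=\Lambda'}f(\omega),\qquad\text{so that}\qquad\Theta_f(gx_A)=\sum_{X\in A\Gamma}f(gXg^{-1}).$$
Let $\Theta_f^*$ be the same sum restricted to those $\omega$ which preserve no proper nonzero $\Lambda$-rational subspace. At $gx_A$ this is the sum over irreducible $X$.

**Theorem 2.2.** *Let $A$ be irrational and Diophantine, and let $f\ge0$. For all $a\in\mathcal D$ and $Y\ge1$,*
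$$\int_{\{k:\ \delta(ak\mathbb Z^n)>Y\}}\Theta_f^*(akx_A)\,dk\ll Y^{-c}.$$

For a measure $\lambda$ on $G$, let $\lambda^a$ be the image of $dk\times\lambda$ under
$$(k,X)\mapsto(k,\,akX(ak)^{-1}).$$
Note that $m^a=dk\times m$. Let $\nu$ be counting measure on the irreducible elements of $A\Gamma$.

**Theorem 2.3.** *Let $A$ be irrational and Diophantine. Then $\nu^a\to dk\times m$ vaguely on $K\times G$ as $a\to\infty$ in $\mathcal D$.*

## 3. The upper bounds.

### 3.1. Counting flags.

**Lemma 3.1.** *Let $\Omega\subset G$ be compact and $C_0>0$. Uniformly in $\Lambda,\Lambda'\in\mathcal X$ and $v\in\mathbb R^{n-1}$:*

(i) $\#\{\omega\in\Omega:\omega\Lambda=\Lambda'\}\ll\delta(\Lambda)$.

(ii) *The flags with $|v_\Lambda(F)-v|\le C_0$ have total weight $\ll\delta(\Lambda)$.*

*Proof.* (i) It suffices to count the elements of $\Omega^{-1}\Omega$ preserving $\Lambda$. In a Minkowski reduced basis these are integer matrices whose $(i,j)$ entry is $O(\lambda_j/\lambda_i)$. There are $O(\delta(\Lambda))$ of them.

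(ii) Denote the total weight by $\Phi_{C_0}(\Lambda)$. Its mean over $\mathcal X$ is computed by Siegel's unfolding (compare [SKim]). The rational flags of $\mathbb Z^n$ form one $\Gamma$-orbit, and in Iwasawa coordinates Haar measure has density $e^{\rho(\cdot)}$, which cancels the weight. So the mean is finite and independent of $v$.

Let $O$ be a compact neighbourhood of the identity. Then $\Phi_{C_0}(\Lambda)\ll\Phi_{C_0+C}(o\Lambda)$ for $o\in O$. Integrate over $O$, and note that by (i) the fibres of $o\mapsto o\Lambda$ have size $O(\delta(\Lambda))$. ∎

Let $d\eta$ be the $K$-invariant probability measure on real flags. Write $\hat\eta_j$ for a unit Plücker vector of $\eta_j$, and put $\sigma_g(\eta)=(\log\|g^{-1}\hat\eta_j\|)_j$. The Jacobian of $g\in G$ at $\eta$ is $\prod_j\|g\hat\eta_j\|^{-2}$. Therefore, for every $\Lambda$-rational flag $F$ and measurable $\psi\ge0$,
$$\int_Kw_{gk\Lambda}(gkF)\,\psi(gkF)\,dk=w_\Lambda(F)\int\psi\,d\eta.\tag{3.1}$$
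Also $v_\Lambda(F)=v_{gk\Lambda}(gkF)+\sigma_g(gkF)$. Summing (3.1) over $F$ gives, for any measurable set $\mathcal A$ of pairs of flags,
$$\int_K\#\{F:|v_{gk\Lambda}(gkF)-v|\le C_0,\ (F,gkF)\in\mathcal A\}\,dk\ \ll\ e^{\rho(v)}\int\sum_{\substack{F:\ (F,\eta)\in\mathcal A\\|v_\Lambda(F)-v-\sigma_g(\eta)|\le C_0}}w_\Lambda(F)\,d\eta.\tag{3.2}$$
By Lemma 3.1(ii), the inner sum is $O(\delta(\Lambda))$ for each $\eta$.

**Lemma 3.2.** *For $g\in G$, $a\in\mathcal D$ and $L\ge1$:*

(i) $\int_{\{\delta(gk\Lambda)\le e^L\}}\delta(gk\Lambda)\,dk\ll L^{n-1}\delta(\Lambda)$.

(ii) $\Pr(\delta(gk\Lambda)>e^L)\ll e^{-L/2}\delta(\Lambda)$.

(iii) $\int_K\delta(ak\Lambda)\,dk\ll(1+|a|)^{n-1}\delta(\Lambda)$.

*Proof.* By (3.2), the probability that $gk\Lambda$ has a reduced flag whose vector lies in the unit cube at $v$ is $\ll e^{\rho(v)}\delta(\Lambda)$. On this event $\delta(gk\Lambda)\asymp e^{-\rho(v)}$. Now sum over cubes, using (M1). In (iii) only $O((1+|a|)^{n-1})$ cubes occur, because $ak$ changes each successive minimum by a factor $e^{O(|a|)}$. ∎

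### 3.2. Non-concentration of rational flags.

Call $\eta$ *$r$-generic* if $|\langle\hat\eta_j,\hat E_j\rangle|\ge e^{-r}$ for all $j$. The flags which are not $r$-generic have measure $\ll e^{-cr}$. If $\eta$ is $r$-generic and $a\in\mathcal D$, then
$$\tau_j(a)-r\le\sigma_a(\eta)_j\le\tau_j(a),\qquad\operatorname{dist}(a^{-1}\eta_j,E_j)\ll e^{r-\alpha_j(a)}.\tag{3.3}$$
Indeed, $\hat E_j$ is an eigenvector of $a^{-1}$ with eigenvalue $e^{\tau_j(a)}$, and the remaining eigenvalues on $\bigwedge^j\mathbb R^n$ are at most $e^{\tau_j(a)-\alpha_j(a)}$.

Fix $r_0$ so that the $r_0$-generic flags have measure at least $1/2$. By (3.1),
$$w_\Lambda(F)\le2\int_{\{k:\ akF\text{ is }r_0\text{-generic}\}}w_{ak\Lambda}(akF)\,dk.\tag{3.4}$$

The next lemma improves Lemma 3.1(ii) by a power for flags that avoid subspaces of very small covolume.

**Lemma 3.3.** *There is $c_1\in(0,1)$ such that, for all $\Lambda$ and $L\ge2$, the flags with*
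$$|v_\Lambda(F)|\le L\quad\text{and}\quad\min_jv_\Lambda(F)_j\ge-c_1\log\delta(\Lambda)$$
*have total weight $\ll L^C\delta(\Lambda)^{1-c_1}$.*

*Proof.* Choose $j$ maximising $e^D=\lambda_{j+1}/\lambda_j$, so that $D\asymp\log\delta(\Lambda)$. By Lemma 3.1(ii) we may assume that $D$ is large, and by (M2) that $D\ll L$.

Let $W$ be the $j$-th member of a reduced flag. Since $(\lambda_1\cdots\lambda_j)^n\asymp\prod_{i\le j<i'}\lambda_i/\lambda_{i'}$, we have $d_\Lambda(W)\ll e^{-D/2}$. So if $c_1$ is small, all the flags considered have $F_j\ne W$. The integral Plücker vectors of $F_j$ and $W$ are then independent vectors of $\bigwedge^j\Lambda$, and (M3) gives $\operatorname{dist}(F_j,W)\ge e^{-O(L)}$. It therefore suffices to fix an integer $0\le t\ll L$ and bound the weight $\Sigma_t$ of those flags with
$$e^{-t-1}<\operatorname{dist}(F_j,W)\le e^{-t}.$$

Let $b_s\in\mathcal D$ have $\alpha_j(b_s)=s$ and all other $\alpha_i$ zero. Take $s=t+D/2$. If $b_skF$ is $r_0$-generic, then $\operatorname{dist}(kF_j,E_j)\ll e^{-s}$ by (3.3). Hence $k$ lies in
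$$K_t=\{k:e^{-t-2}\le\operatorname{dist}(kW,E_j)\le e^{-t+1}\}.$$
By (3.4) and Lemma 3.1(ii),
$$\Sigma_t\ll L^{n-1}\int_{K_t}\delta(b_sk\Lambda)\,dk.\tag{3.5}$$

We claim that for $k\in K_t$ every reduced flag of $b_sk\Lambda$ contains $b_skW$. Write $k=k_1k_0$ with $k_0W=E_j$ and $\|k_1-I\|\ll e^{-t}$. Then
$$b_sk=b_{D/2}\,(b_tk_1b_t^{-1})\,b_tk_0,$$
and the middle factor is bounded. The space $W$ is spanned by lattice vectors of length at most $\lambda_j$, while lattice vectors outside $W$ are at distance $\gg e^D\lambda_j$ from $W$. The map $b_tk_0$ does not decrease the ratio of these two quantities. The other two factors change ratios of lengths by $O(e^{D/2})$. This proves the claim.

Such a reduced flag has the form $b_skF^*$, where $F_j^*=W$ and $|v_\Lambda(F^*)|\ll L$. It is not $(D/4)$-generic, since otherwise (3.3) would give $\operatorname{dist}(kW,E_j)\ll e^{-t-D/4}$. By (M1), (3.1) and Lemma 3.1(ii),
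$$\int_{K_t}\delta(b_sk\Lambda)\,dk\ll e^{-cD}\sum_{|v_\Lambda(F^*)|\ll L}w_\Lambda(F^*)\ll L^{n-1}e^{-cD}\delta(\Lambda).$$
Together with (3.5), this proves the lemma. ∎

A *test polynomial* is a function $P$ of a real flag, given by a polynomial of degree at most four in the entries of the projections $\pi_{F_j}$, with $\sup|P|=1$. These functions lie in a fixed finite-dimensional space of analytic functions on a compact connected manifold. So they are uniformly Lipschitz, and $\{|P|\le\varepsilon\}$ has measure $\ll\varepsilon^c$, uniformly in $P$.

**Lemma 3.4.** *Let $P$ be a test polynomial and let $\sigma,L\ge2$. The flags with*
$$\sigma\le v_\Lambda(F)_j\le L\ \text{ for all }j\qquad\text{and}\qquad|P(F)|\le e^{-\sigma}$$
*have total weight $\ll L^Ce^{-c\sigma}\delta(\Lambda)$.*

*Proof.* We may assume $\sigma\le L$. Choose $a\in\mathcal D$ with every $\alpha_j(a)$ equal to $s=\sigma/n^2$. For the flags in question, all coordinates of $v_{ak\Lambda}(akF)$ lie in $[0,CL]$.

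If $akF$ is $r_0$-generic, then $F$ is within $O(e^{-s})$ of $k^{-1}E$. So $k$ lies in $K'=\{k:|P(k^{-1}E)|\le Ce^{-s}\}$, a set of measure $\ll e^{-cs}$. By (3.4), Lemma 3.3 and Hölder's inequality, the total weight is
$$\ll L^C\int_{K'}\delta(ak\Lambda)^{1-c_1}dk\le L^C\Pr(K')^{c_1}\Big(\int_K\delta(ak\Lambda)\,dk\Big)^{1-c_1}.$$
Now apply Lemma 3.2(iii). ∎

### 3.3. Nearly common subspaces.

For the rest of this section $A$ is irrational and Diophantine. We first record how to split a spherical average into two steps.

**Lemma 3.5.** *There is a compact $O\subset G$ such that, for $a,b\in\mathcal D$ and measurable $\mathcal E\subset\mathcal X^2$,*
$$\Pr\nolimits_k(bakx_A\in\mathcal E)\ll\Pr\nolimits_{k,k'}(bk'akx_A\in O\mathcal E).$$

*Proof.* The $k'$ whose lower right minors are all at least $1/2$ form a set of positive measure. For such $k'$ we have $\|\bigwedge^i(bk'a)\|\asymp\|\bigwedge^i(ba)\|$ for all $i$. So the singular values of $bk'a$ and $ba$ are comparable, which means that $bk'a\in O\,ba\,K$. Now use the invariance of $dk$. ∎

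Let $\mathcal H(\Lambda,\Lambda')=\{Z\in M_n(\mathbb R):Z\Lambda'\subset\Lambda\}$. This is a unimodular lattice for the trace inner product, and
$$\mathcal H(gx_A)=g\,M_n(\mathbb Z)A^{-1}g^{-1}.$$
Write $Z^\circ$ for the traceless part of $Z$. As in [Kim, KO], we obtain an avoidance estimate from quantitative non-divergence.

**Lemma 3.6.** *There is $C_2$ with the following property. If $r\ge1$ and $|a|\ge C_2r$, then the probability that $\mathcal H(akx_A)$ contains $Z\neq0$ with $\|Z\|\le e^r$ and $\|Z^\circ\|\le e^{-2r}$ is $\ll e^{-cr}$.*

*Proof.* We first show that
$$\|Z^\circ\|\gg\|Z\|^{-\mu}\qquad\text{for all nonzero }Z=NA^{-1},\ N\in M_n(\mathbb Z).\tag{3.6}$$
We have $\|Z\|\gg1$. Suppose $\|Z^\circ\|\le c\|Z\|^{-\mu}$ with $c$ small. For $x\in\{e_1,\dots,e_n,\sum e_i\}$, the nonzero integer vector $Nx=ZAx$ makes an angle $O(\|Z^\circ\|)$ with $Ax$. By (1.1) the two vectors are parallel. So $A^{-1}N$ is scalar, contradicting irrationality.

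We use [KM, Theorem 5.2] in the following form. Let $u\mapsto g(u)$ be a polynomial map from a Euclidean space to $SL_N(\mathbb R)$. Suppose that, for every nonzero primitive subgroup $\Delta\subset\mathbb Z^N$, the supremum of the covolume of $g(u)\Delta$ over the unit ball is at least $c_0$. Then the set of $u$ in that ball for which $g(u)\mathbb Z^N$ has a nonzero vector shorter than $\varepsilon$ has measure $\ll\varepsilon^c$. The constants depend only on $c_0$, the degree and the dimensions.

Let $U_0$ be the unit ball in the group of lower unipotent matrices. Cover $K$ by finitely many sets on which $k=puk_i$, where $k_i\in K$ is fixed, $p$ is bounded and upper triangular, and $u\in U_0$ is distributed with bounded density. Note that $apa^{-1}$ is bounded.

Let $\Xi$ multiply scalar matrices by $e^{-2r}$ and traceless matrices by $e^{2r/(n^2-1)}$. It has determinant one and commutes with conjugation. On the event in question, the lattice $\Xi\operatorname{Ad}(auk_i)\mathcal H(x_A)$ has a nonzero vector of length $O(e^{-r})$. So it suffices to prove
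$$\sup_{u\in U_0}\|\Xi\,auk_i\,z\|\gg1\tag{3.7}$$
for every nonzero decomposable $z\in\bigwedge^q\mathcal H(x_A)$ and $1\le q\le n^2$.

Write $z=z_0+z_1$, where $z_0$ is $G$-invariant and $z_1$ lies in the sum of the nontrivial irreducible subrepresentations. In an irreducible representation, the coordinate of $uy$ along the weight most expanded by $\mathcal D$ cannot vanish for all $u\in U_0$ unless $y=0$. This follows from the density of the big Bruhat cell. In a nontrivial irreducible representation, $a$ multiplies that coordinate by at least $e^{c|a|}$. Since $\Xi$ shrinks no exterior vector by more than the factor $e^{-2r}$, the left side of (3.7) is
$$\gg\|\Xi z_0\|+e^{c|a|-2r}\|z_1\|.$$

The only conjugation-invariant subspaces of $M_n(\mathbb R)$ are $0$, $\mathbb RI$, $\mathfrak{sl}_n$ and $M_n(\mathbb R)$. Also $\|z\|\gg1$. For large $C_2$, (3.7) now follows in each degree.

* If $2\le q\le n^2-2$, compactness of the Grassmannian gives $\|z_1\|\gg\|z\|$.
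* If $q\ge n^2-1$, then $\|\Xi z_0\|\ge\|z_0\|$.
* If $q=1$, then by (3.6) the lower bound is $\gg e^{-2r}\|z\|+e^{c|a|-2r}\|z\|^{-\mu}\gg1$. ∎

For $M,\ell\ge1$, let $\mathcal C_M(\ell)$ be the set of pairs $(\Lambda,\Lambda')$ admitting a $\Lambda$-rational $W$ and a $\Lambda'$-rational $W'$ of equal dimension with
$$d_\Lambda(W),\,d_{\Lambda'}(W')\le e^\ell,\qquad0<\operatorname{dist}(W,W')\le e^{-M\ell}.$$
The next proof uses the principle, familiar from [EMM2], that many approximate rational relations force a good rational approximation.

**Proposition 3.7.** *There is $M$ such that $\Pr(akx_A\in\mathcal C_M(\ell))\ll e^{-c\ell}$ for all $a\in\mathcal D$ and $\ell\ge1$.*

*Proof.* Choose constants $R_1,R_2,R_3,M$ in this order, each large in terms of the previous ones. We may assume that $\ell$ is large.

Suppose $|a|\le R_3\ell$. Pulling $W,W'$ back by $ak$ gives distinct subspaces of covolume at most $e^{O(R_3\ell)}$ and at distance at most $e^{O(R_3\ell)-M\ell}$. This contradicts (1.1), so the event is empty.

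Now suppose $|a|>R_3\ell$. Write $a=ba'$, where $b$ and $a'$ are positive powers of $a$ and $|b|=L=R_1\ell$. Put $(\Lambda,\Lambda')=a'kx_A$. By Lemma 3.5 it suffices to bound the probability that
$$bk'(\Lambda,\Lambda')\in O\,\mathcal C_M(\ell).\tag{3.8}$$
By Lemma 3.2(ii), we may discard the event that one of $\delta(\Lambda)$, $\delta(\Lambda')$, $\delta(bk'\Lambda)$ exceeds $e^\ell$.

Let $\mathcal P$ be the set of all pairs $(W,W')$ of subspaces of equal dimension, rational for $\Lambda$ and $\Lambda'$ respectively, with covolumes at most $e^{2nL}$ and distance at most $e^{-R_2\ell}$. This set does not depend on $k'$. It contains the pullback of any pair witnessing (3.8). Put
$$\mathcal L=\{Z\in M_n(\mathbb R):ZW'\subset W\text{ for all }(W,W')\in\mathcal P\}.$$

By (M3), $\mathcal L^\perp$ has a basis of matrices $\xi y^{\mathsf T}$ of norm at most $e^{O(L)}$, where $\xi\in\Lambda^*\cap W^\perp$, $y\in\Lambda'\cap W'$ and $(W,W')\in\mathcal P$. These lie in the dual lattice of $\mathcal H(\Lambda,\Lambda')$, whose minima are at least $e^{-O(\ell)}$. So their wedge product has norm between $e^{-O(L)}$ and $e^{O(L)}$. Each has inner product at most $e^{O(L)-R_2\ell}$ in absolute value with $I$. It follows that
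$$\operatorname{dist}(I,\mathcal L)\le e^{O(L)-R_2\ell},$$
and that $\mathcal L\cap\mathcal H(\Lambda,\Lambda')$ is a lattice in $\mathcal L$ of covolume at most $e^{O(L)}$. In particular $\mathcal L$ contains an invertible matrix $Z_0$.

*Case 1: $\dim\mathcal L=1$.* A generator $Z$ of $\mathcal L\cap\mathcal H(\Lambda,\Lambda')$ satisfies $\|Z\|\le e^r$ and $\|Z^\circ\|\le e^{-2r}$ with $r=R_2\ell/3$. By Lemma 3.6 this happens for a set of $k$ of measure $\ll e^{-c\ell}$.

*Case 2: $\dim\mathcal L\ge2$.* Fix $k$. Choose $Z\in\mathcal L$ not proportional to $Z_0$. The non-scalar matrix $Y=ZZ_0^{-1}$ preserves the first member of every pair in $\mathcal P$. For $1\le j<n$, a multiple of the squared Frobenius norm of $(I-\pi_{F_j})Y\pi_{F_j}$ is a test polynomial $P_j$.

Suppose (3.8) holds. By (M3), the witnessing subspace of $bk'\Lambda$ belongs to a flag $bk'F$ with $|v_{bk'\Lambda}(bk'F)|=O(\ell)$. This flag has $P_j(F)=0$ for some $j$. Apply (3.2) to each of the relevant unit cubes, noting that $e^{\rho(v)}\le e^{O(\ell)}$.

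The $\eta$ which are not $(L/2n)$-generic contribute $\ll e^{O(\ell)-cL}$. For the other $\eta$, (3.3) shows that all coordinates of $v_\Lambda(F)$ lie in $[L/4n,CL]$, so Lemma 3.4 applies. Thus the probability of (3.8) in $k'$ is $\ll L^Ce^{O(\ell)-cL}$. This is $\ll e^{-\ell}$ when $R_1$ is large. ∎

### 3.4. Proof of Theorem 2.2.

Let $\mathcal M(v,C_0)$ be the set of pairs $(\Lambda,\Lambda')$ having rational flags $F,F'$ with
$$|v_\Lambda(F)-v|\le C_0,\qquad|v_{\Lambda'}(F')-v|\le C_0,\qquad F_j\ne F_j'\ \text{ for all }j.$$
Using only one of the two lattices, (3.2) bounds the probability of this event by $O(e^{\rho(v)})$. We need an exponential improvement.

**Proposition 3.8.** *For fixed $C_0$, all $a\in\mathcal D$ and all $v\in(-\infty,0]^{n-1}$,*
$$\Pr(akx_A\in\mathcal M(v,C_0))\ll e^{\rho(v)-c|v|}.$$

*Proof.* Put $h=|v|$. We may assume that $h$ is large and that the event is nonempty. Rational subspaces of $\mathbb Z^n$ have covolume at least one, so $-v_j\le\tau_j(a)+C_0$.

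We split $a$ at the moment when the flags are expected to enter the cusp. Set
$$\theta=\min\Big(1,\max_j\frac{-v_j}{\tau_j(a)}\Big),\qquad b=a^\theta,\qquad a'=a^{1-\theta},\qquad u_j=v_j+\tau_j(b).$$
Then
$$|b|\asymp h,\qquad|u|\ll h,\qquad-C_0\le\min_ju_j\le0.$$
Choose $p$ with $\alpha_p(b)\ge|b|/n$. Choose $C_1$ with $O\mathcal M(v,C_0)\subset\mathcal M(v,C_1)$, and define
$$Q(\Lambda,\Lambda')=e^{-\rho(v)}\Pr\nolimits_{k'}\big(bk'(\Lambda,\Lambda')\in\mathcal M(v,C_1)\big).$$
By Lemma 3.5 it suffices to show that $\int_KQ(a'kx_A)\,dk\ll e^{-ch}$.

Write $(\Lambda,\Lambda')=a'kx_A$. By (M2), $Q$ vanishes unless $\delta(\Lambda),\delta(\Lambda')\le e^{O(h)}$. So Lemma 3.2(i) gives
$$\int_{\{Q\ne0\}}(\delta(\Lambda)+\delta(\Lambda'))\,dk\ll h^{n-1}.\tag{3.9}$$

*Choice of scales.* Let $R$ be a large constant, let $\varepsilon$ be small in terms of $R$ and $M$, and put $r=\varepsilon h$. By the pigeonhole principle there is $\ell\in\{R^2r,\dots,R^{n+1}r\}$ such that no $u_j$ lies in $(\ell,R\ell]$. The set $J=\{j:u_j\le\ell\}$ is nonempty. We take $\varepsilon$ so small that
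$$(2M+R)\ell\le|b|/4n.\tag{3.10}$$

Call a $\Lambda$-rational flag $F$ and a $\Lambda'$-rational flag $F'$ *partners* if $F_j\neq F_j'$ for all $j$ and
$$|v_\Lambda(F)-u|\le2r,\qquad|v_{\Lambda'}(F')-u|\le2r,\qquad\operatorname{dist}(F_p,F_p')\le e^{-|b|/2n}.$$
If $bk'F$ and $bk'F'$ witness membership in $\mathcal M(v,C_1)$ and both are $r$-generic, then $F$ and $F'$ are partners by (3.3). Let $\Sigma$ and $\Sigma'$ be the total weights of the flags of $\Lambda$ and of $\Lambda'$ which have a partner. Applying (3.2) to each lattice gives
$$Q(\Lambda,\Lambda')\ll e^{-cr}(\delta(\Lambda)+\delta(\Lambda'))+\min(\Sigma,\Sigma').$$
The first term is acceptable by (3.9). For the second there are three cases.

*Case 1: $\delta(\Lambda)>e^{Rr}$ or $\delta(\Lambda')>e^{Rr}$.* The vector of a flag with a partner has all coordinates at least $-3r$. If $R\ge3/c_1$, then Lemma 3.3 applies to the lattice with large $\delta$ and gives
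$$\min(\Sigma,\Sigma')\ll h^Ce^{-r}(\delta(\Lambda)+\delta(\Lambda')).$$
This is acceptable by (3.9).

*Case 2: $\delta(\Lambda),\delta(\Lambda')\le e^{Rr}$ and $(\Lambda,\Lambda')\in\mathcal C_M(2\ell)$.* Here $\Sigma\ll h^{n-1}e^{Rr}$ by Lemma 3.1(ii). By Proposition 3.7 this case has probability $\ll e^{-cR^2r}$. So it contributes $\ll h^{n-1}e^{-r}$ when $R$ is large.

*Case 3: $\delta(\Lambda),\delta(\Lambda')\le e^{Rr}$ and $(\Lambda,\Lambda')\notin\mathcal C_M(2\ell)$.* Any partners now satisfy
$$\operatorname{dist}(F_j,F'_j)>e^{-2M\ell}\qquad\text{for all }j\in J.$$
If partners exist, then $p\notin J$ by (3.10). Let $i<p<j$ be the neighbours of $p$ in $J\cup\{0,n\}$, with the convention $F_0=0$ and $F_n=\mathbb R^n$. By (M3) there are at most $e^{O(\ell)}$ choices for $(F_i,F_j,F_i',F_j')$. Fix one, and put $V=F_j\cap F_i^\perp$. We show that $F_p\cap V$ lies very near a fixed proper subvariety.

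* Suppose $i\in J$. Choose a unit vector $x\in F_i'$ at distance more than $e^{-2M\ell}$ from $F_i$. Since $x\in F_p'$, it is within $e^{-|b|/2n}$ of $F_p$. So $y=\pi_Vx$ has length at least $e^{-2M\ell}/2$. By (3.10), the unit vector $y/\|y\|$ is within $e^{-R\ell}$ of $F_p\cap V$.
* Suppose $i=0$. Then $j\in J$ and $V=F_j$. Choose a unit vector $x\perp F_j'$ such that $y=\pi_Vx$ has length more than $e^{-2M\ell}$. Since $x\perp F_p'$, the projection of $y/\|y\|$ to $F_p$ has length at most $e^{-R\ell}$.

In both situations the flag induced by $F$ on $V$ satisfies $|P|\le e^{-R\ell}$, for a test polynomial $P$ on the flags of $V$ which depends only on the fixed choices.

The flag $F$ is determined by the flags it induces on the three lattices in $F_i$, $F_j/F_i$ and $\mathbb R^n/F_j$. Rescale these lattices to be unimodular. By (M3) each has $\delta\le e^{O(\ell)}$. The logarithmic covolumes of the induced flags differ from those of $F$ by $O(\ell)$, so $w_\Lambda(F)$ is $e^{O(\ell)}$ times the product of the three weights.

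In the middle lattice all these logarithmic covolumes lie in $[R\ell/2,Ch]$, because $J$ has no element between $i$ and $j$. Apply Lemma 3.4 to the middle lattice and Lemma 3.1(ii) to the other two. For large $R$ this gives
$$\Sigma\ll h^Ce^{O(\ell)-cR\ell}\ll h^Ce^{-r}.$$

Adding the contributions, $\int_KQ(a'kx_A)\,dk\ll h^Ce^{-c\varepsilon h}$, as required. ∎

*Proof of Theorem 2.2.* Suppose $\omega$ contributes to $\Theta_f^*(\Lambda,\Lambda')$. Let $F$ be a reduced flag of $\Lambda$ and put $F'=\omega F$. Since $\omega$ is bounded, $v_{\Lambda'}(F')=v_\Lambda(F)+O(1)$. Since $\omega$ preserves no proper nonzero $\Lambda$-rational subspace, $F'_j\ne F_j$ for all $j$.

By (M1), $(\Lambda,\Lambda')\in\mathcal M(v,C_0)$ for some integer vector $v$ with nonpositive coordinates and $e^{-\rho(v)}\asymp\delta(\Lambda)$. Here $C_0$ depends only on $f$. Also $\Theta_f^*\ll\delta(\Lambda)$ by Lemma 3.1(i). By Proposition 3.8, the integral in the theorem is
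$$\ll\sum_{|v|\ge c\log Y-C}e^{-c|v|}\ll Y^{-c}.\qquad∎$$

## 4. Ergodic theorems.

**Lemma 4.1.** *If $A$ is irrational, then $Gx_A$ is dense in $\mathcal X^2$.*

*Proof.* The diagonal is a maximal connected subgroup of $G\times G$. By Ratner's theorem [Rat], the orbit is either dense or closed with finite volume. In the second case $\Gamma\cap A\Gamma A^{-1}$ has finite index in $\Gamma$, so it spans $M_n(\mathbb Q)$. Conjugation by $A^{-1}$ is then an automorphism of $M_n(\mathbb Q)$. By the Skolem–Noether theorem, $A$ is proportional to a rational matrix. ∎

**Lemma 4.2.** *Suppose Radon measures $\lambda_i$ on $K\times G$ converge vaguely to a multiple $\lambda$ of $dk\times m$. Then $\lambda_i(S)-\lambda(S)\to0$ uniformly over any semialgebraic family of subsets $S$ of a fixed compact set.*

*Proof.* Let $d=\dim(K\times G)$. The relative boundary of $S$ is semialgebraic, of bounded complexity and of dimension less than $d$. So it can be covered by $O(\varepsilon^{1-d})$ balls of radius $\varepsilon$, uniformly in $S$ [YC, Chapter 5].

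Cover the compact set by finitely many disjoint cells of diameter at most $\varepsilon$ with null boundaries. The cells meeting both $S$ and its complement lie within $O(\varepsilon)$ of the boundary of $S$, so they have total $\lambda$-measure $O(\varepsilon)$. The measures converge on each cell, and the lemma follows. ∎

**Lemma 4.3.** *Let $A$ be irrational and let $0\le\beta\in C_c(\mathcal X)$. Then, as $a\to\infty$ in $\mathcal D$,*
$$\beta(ak\mathbb Z^n)\,d\nu^a(k,\omega)\to\Big(\int_{\mathcal X}\beta\Big)\,dk\,dm(\omega)\quad\text{vaguely.}$$

*Proof.* First replace $\nu$ by counting measure on all of $A\Gamma$. The function $\beta(\Lambda)\Theta_f(\Lambda,\Lambda')$ is continuous and compactly supported on $\mathcal X^2$. Unfolding in $\Lambda'$ shows that its mean is $\int\beta\int f\,dm$. So convergence against the functions $\phi(k)f(\omega)$ follows from Lemma 4.1 and Shah's theorem.

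It remains to discard the reducible elements. Let $\mathcal L$ be the space of matrices preserving every subspace that is rational for both $\mathbb Z^n$ and $A\mathbb Z^n$. It is spanned by elements of $M_n(\mathbb Z)A^{-1}$, and it contains $I$. Since $A$ is irrational, it contains a non-scalar matrix $Y$.

If $X\in A\Gamma$ preserves a rational subspace $W$, then $W=XW$ is also $A\mathbb Z^n$-rational, so $Y$ preserves $W$. The reducible part of our measure is therefore carried by
$$S_a=\{(k,\omega):\omega\text{ and }akY(ak)^{-1}\text{ have a common proper nonzero invariant subspace}\}.$$
These sets form a semialgebraic family, and each is null. Indeed, almost every $\omega$ has finitely many invariant subspaces. After a random rotation, almost surely none of the proper nonzero ones is preserved by a given non-scalar matrix. By Lemma 4.2, the mass of $S_a$ in any compact set tends to zero. ∎

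*Proof of Theorem 2.3.* We truncate as in [EMM1]. The set $\{\delta\le Y\}$ is compact, so we may choose $\beta\in C_c(\mathcal X)$ with $0\le\beta\le1$ and $\beta=1$ on it. By Theorem 2.2, the measure $(1-\beta(ak\mathbb Z^n))\,d\nu^a$ has mass $O(Y^{-c})$ on any fixed compact set, uniformly in $a$. Apply Lemma 4.3 and let $Y\to\infty$. ∎

## 5. Proof of Theorem 1.1.

### 5.1. Volume estimates.

Put $\kappa(g)=\|g\|\,\|g^{-1}\|$ and $V(T)=m\{g:\kappa(g)\le T\}$. In Cartan coordinates $g=k_1ak$ we have $\kappa(g)=e^{|a|}$ and $dm=\mathcal J(a)\,dk_1\,da\,dk$. The density satisfies
$$\mathcal J(a)\ll\exp\sum_jj(n-j)\alpha_j(a),$$
with the reverse inequality when all $\alpha_j(a)\ge1$. The maximum of $j(n-j)$ is $\lfloor n^2/4\rfloor$, attained $1+\epsilon_n$ times. Hence, for large $T$,
$$V(T)\asymp T^{\lfloor n^2/4\rfloor}(\log T)^{\epsilon_n}.\tag{5.1}$$

**Lemma 5.1.** *There is a semialgebraic map $X\mapsto g_X\in G$ such that $\kappa(g_X)\ll H(X)$ and $\|g_XXg_X^{-1}\|\ll1$ whenever $\chi(X)\in B$.*

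*Proof.* Consider the quadratic form $q_X(y)=\sum_{0\le j<n}\|X^jy\|^2$. It satisfies $\|y\|^2\le q_X(y)\ll H(X)^2\|y\|^2$. By the Cayley–Hamilton theorem, $q_X(Xy)\ll q_X(y)$. Let $g_X$ be the positive square root of the matrix of $q_X$, scaled to have determinant one. ∎

From now on let $O=\{g\in G:\|g\|\le2\}$. Let $S(k_1,a,T)$ be the set of $(k,\omega)$ for which $X=(ak)^{-1}\omega\,ak$ satisfies
$$X\in R_T\quad\text{and}\quad k_1ak\in Og_X.$$
These sets form a semialgebraic family. By Lemma 5.1 they lie in a fixed compact set $K\times\Omega$, and they are empty unless $\kappa(a)\le CT$. Since $m(Og_X)=m(O)$, Fubini's theorem gives, for any Radon measure $\lambda$ on $G$,
$$\lambda(R_T)=\frac1{m(O)}\int_K\int_{\{\kappa(a)\le CT\}}\lambda^a(S(k_1,a,T))\,\mathcal J(a)\,da\,dk_1.\tag{5.2}$$

For a lower bound, let $B^\circ$ be the interior of $B$ and define the open set
$$\Omega_0=\{\omega\in G:\ \chi(\omega)\in B^\circ,\ \|\omega\|<C_3,\ |\det(e_n,\omega e_n,\dots,\omega^{n-1}e_n)|>1/C_3\}.$$
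It is nonempty for large $C_3$, as companion matrices show.

**Lemma 5.2.** *For any Radon measure $\lambda$ on $G$, with constants depending on $C_3$,*
$$\lambda(R_T)\gg\int_{\{\kappa(a)\le T/C\}}\lambda^a(K\times\Omega_0)\,\mathcal J(a)\,da.$$

*Proof.* If $\omega=gXg^{-1}\in\Omega_0$ and $\kappa(g)\le T/C$, then $X\in R_T$. So it suffices to show that, for each $X$, the set of $k_1ak$ with $akX(ak)^{-1}\in\Omega_0$ has bounded Haar measure.

Suppose $g=ak$ and $g'=a'k'$ conjugate $X$ to $\omega,\omega'\in\Omega_0$. Put $z=g'g^{-1}$. Then $\|ze_n\|\le\|g'\|/\|g\|$ and $z\omega^je_n=\omega'^jze_n$. The determinant condition on $\omega$ gives $\|z\|\ll\|g'\|/\|g\|$. By symmetry $\|z^{-1}\|\ll\|g\|/\|g'\|$. So $\kappa(z)\ll1$, and the set lies in a translate of a fixed compact set. ∎

**Corollary 5.3.** *There is $C_{B,H}>0$ with $m(R_T)\sim C_{B,H}T^{\lfloor n^2/4\rfloor}(\log T)^{\epsilon_n}$.*

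*Proof.* Taking $\lambda=m$ in (5.2) and Lemma 5.2 gives $m(R_T)\asymp V(T)$. Up to a constant, $m(R_T)$ is the Lebesgue volume of the semialgebraic cone $\{tX:0<t<1,\ X\in R_T\}$.

By [CLR], such a volume is a polynomial in globally subanalytic functions of $T$ and their logarithms. Puiseux expansion at infinity then shows that it is asymptotic to $cT^x(\log T)^y$ for some $c,x,y$. The exponents are determined by (5.1). ∎

### 5.2. Proof of Theorems 1.1 and 2.1.

*Proof of Theorem 1.1.* By Theorem 2.3 and Lemma 4.2,
$$\sup_{k_1,T}\big|\nu^a(S(k_1,a,T))-m^a(S(k_1,a,T))\big|\to0\qquad\text{as }a\to\infty.$$
This quantity is also bounded on compact subsets of $\mathcal D$. Subtracting the identities (5.2) for $\nu$ and for $m$, we obtain
$$N_A^*(T)-m(R_T)=o(V(CT))=o(m(R_T)).$$
Corollary 5.3 completes the proof. ∎

*Proof of Theorem 2.1.* (I) Let $\lambda$ be counting measure on $A\Gamma$. Lemmas 3.1(i) and 3.2(iii) give $\lambda^a(K\times\Omega)\ll(1+|a|)^{n-1}$. Insert this in (5.2).

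(II) Let $\beta\in C_c(\mathcal X)$ with $0\le\beta\le1$. In (5.2), bound $\nu^a$ from below by $\beta(ak\mathbb Z^n)\nu^a$. Lemmas 4.2 and 4.3 show that the lower limit is at least $\int\beta$, which can be taken arbitrarily close to one. ∎

## 6. Counterexamples.

For suitable rational $A$, the coset $A\Gamma$ has more points in $R_T$ than the volume predicts. We transfer this excess to irrational matrices by the Baire category argument of [EMM1].

**Theorem 6.1.** *Let $n\ge2$, and suppose $B^\circ$ contains $\chi(X)$ for some $X\in G$ with $n$ distinct real eigenvalues. Then the set of irrational $A$ with*
$$\limsup_{T\to\infty}N_A^*(T)/m(R_T)=\infty$$
*is of second category in $G$.*

*Proof.* By Corollary 5.3 we may replace $B$ by $B^\circ$. Let $\mathcal U$ be the nonempty open set of $A\in G$ with distinct real eigenvalues and $\chi(A)\in B$. The rational matrices which are diagonalisable over $\mathbb Q$ are dense in $\mathcal U$. Fix such an $A$, and choose $C_3$ so that $\Omega_0$ contains a $G$-conjugate of $A$.

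The group $\Gamma_A=\Gamma\cap A\Gamma A^{-1}$ is a lattice, and it preserves $A\Gamma$ under conjugation. So
$$\Phi(g)=\#\{X\in A\Gamma:gXg^{-1}\in\Omega_0\}$$
is a lower semicontinuous function on $G/\Gamma_A$. The centraliser of $A$ in $\Gamma$ is finite, since its elements are simultaneously diagonalisable with eigenvalues $\pm1$. Keeping only the $\Gamma_A$-conjugates of $A$ and unfolding gives
$$\int_{G/\Gamma_A}\Phi\gg m\{g:gAg^{-1}\in\Omega_0\}.$$
The right side is infinite, because the set is open, nonempty and invariant under the noncompact centraliser of $A$ in $G$.

Shah's theorem on $G/\Gamma_A$ now gives $\int_K\Phi(ak)\,dk\to\infty$ as $a\to\infty$. By Lemma 5.2, $N_A(T)/m(R_T)\to\infty$.

For fixed $T$ the set $R_T$ is open, so $N_A(T)$ is lower semicontinuous in $A$. It follows that the sets
$$\{A\in\mathcal U:\ N_A(T)>i\,m(R_T)\text{ for some }T>i\},\qquad i=1,2,\dots,$$
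are open and dense in $\mathcal U$. The matrices whose entries are linearly independent over $\mathbb Q$ form a residual set. They are irrational and satisfy $N_A=N_A^*$. Baire's theorem completes the proof. ∎
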